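\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
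\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Simultaneous P-modifications]{Simultaneous P-modifications and deformations of log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Koll\'ar--Shepherd-Barron theory of P-resolutions from quotient surface singularities to log canonical singularities of every dimension.
We show that, near a semi-log canonical fiber, a flat morphism of normal varieties has a finitely generated and flat relative canonical algebra, whose Proj is a locally stable family.
The base can be singular and of any dimension, and no base change is needed.
As an application, we describe the components of the deformation space of an isolated singularity of log canonical type through $\bQ$-Gorenstein deformations of its P-modifications.
\end{abstract}

\maketitle

\section{Introduction}

The deformation space of a singularity can be reducible, as Pinkham found for the cone over the rational normal quartic \cite{Pin74}.
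For quotient surface singularities, its components were explained by Koll\'ar and Shepherd-Barron \cite[\S~3]{KSB88}.
The total space of a smoothing need not be $\bQ$-Gorenstein, but it becomes so after a small modification, namely the Proj of its canonical algebra.
The new central fiber is one of finitely many partial resolutions, called P-resolutions.
Each component of the deformation space is swept out by the $\bQ$-Gorenstein deformations of exactly one of them.

There are two directions in which one can try to extend this picture.
The first is to allow worse surface singularities.
Koll\'ar conjectured that the canonical algebra of a smoothing of a rational surface singularity is finitely generated \cite[Conjecture 6.2.1]{Kol91}.
Park and Shin recently gave counterexamples, and showed that finite generation can even vary within one smoothing component \cite{PS26}.

The second direction is to stay with the singularities of the Minimal Model Program and to raise the dimension.
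Here much is known about one-parameter families (see \S~\ref{connections}), but to our knowledge there has been no analog of the description of the components.
This paper provides one.
The main point is to construct the modification over a whole component at once, although its normalization may well be singular.

We say that a normal variety $X$ is \emph{of lc type} (resp.\ \emph{of klt type}) if, Zariski locally, there is a $\bQ$-divisor $\Gamma\geq 0$ such that $(X,\Gamma)$ is log canonical (resp.\ klt).
Thus $K_X$ need not be $\bQ$-Cartier.
A \emph{P-modification} of $X$ is a projective birational morphism $\pi\colon Y\to X$ such that $Y$ is log canonical and $K_Y$ is $\pi$-ample; see Definition \ref{def P} for the non-normal case.

\begin{theorem}\label{main}
Let $f\colon\cX\to S$ be a flat morphism of normal complex varieties.
Let $s\in S$ be a closed point whose fiber $X$ is semi-log canonical or of lc type.
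After replacing $\cX$ with an open neighborhood of $X$, the following hold:
\begin{enumerate}
\item the $\cO_\cX$-algebra $\cR=\bigoplus_{m\geq 0}\omega_{\cX/S}^{[m]}$ is finitely generated and flat over $S$;
\item the family $\cY=\Proj_\cX\cR\to S$ is locally stable; and
\item the fiber $\pi\colon Y\to X$ of $\cY\to\cX$ over $s$ is a P-modification, and $\omega_{\cX/S}^{[m]}|_X=\pi_*\omega_Y^{[m]}$ for every $m\geq 0$.
\end{enumerate}
\end{theorem}

So the sheaves $\omega_{\cX/S}^{[m]}$, $m\geq 0$, are flat even when they do not commute with base change, and a single birational model of $X$ accounts for the failure of base change in all degrees.
The statement is false over a reduced base, since the two components in Pinkham's example lead to different models.

Now let $x\in X$ be an isolated singularity, and let $\Def(X)$ be the base of its miniversal deformation.
For a P-modification $Y\to X$, let $D_Y\to\Def(X)$ be the space of $\bQ$-Gorenstein deformations of $Y$ lying over deformations of $X$; see Definition \ref{def DY}.
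A component of $\Def(X)$ or of $D_Y$ is a \emph{smoothing component} if it does not map into the discriminant.

\begin{theorem}\label{components}
Let $x\in X$ be an isolated singularity of lc type, of dimension $n\geq 2$.
\begin{enumerate}
\item For every P-modification $Y\to X$, the morphism $D_Y\to\Def(X)$ is finite.
\item Every irreducible component $W$ of $\Def(X)$ determines a P-modification $Y_W$ and an irreducible component $Z_W$ of $D_{Y_W}$ that maps birationally onto $W$.
\item The assignment $W\mapsto(Y_W,Z_W)$ is a bijection from the smoothing components of $\Def(X)$ to the pairs $(Y,Z)$, where $Y$ is a P-modification and $Z$ is a smoothing component of $D_Y$.
\item If $X$ is of klt type, then it has finitely many P-modifications, and each $D_Y$ is the base of a versal $\bQ$-Gorenstein deformation of $Y$.
\end{enumerate}
\end{theorem}

For a quotient surface singularity the spaces $D_Y$ are smooth, so $Z$ is determined by $Y$, and we recover the correspondence of \cite[Theorem 3.9]{KSB88}.
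In higher dimensions we do not claim that $D_Y$ is smooth or irreducible.
Two consequences are that the variation found by Park and Shin cannot occur for singularities of lc type (Corollary \ref{cor arcs}), and that toric degenerations can be made $\bQ$-Gorenstein (Corollary \ref{cor toric}).
Example \ref{example} shows that, in every dimension, $Y_W$ can extract a divisor over $x$.

\subsection{Structure of the paper}
In \S~\ref{preliminaries} we state the results we quote and introduce \emph{tame} pairs, a class of possibly non-$\bQ$-Gorenstein singularities suited to induction.
In \S~\ref{section inversion} we prove that tameness passes from a Cartier divisor to the ambient variety, and that it forces finite generation.

In \S~\ref{section smooth} we iterate this result to obtain Theorem \ref{main} over a smooth base.
In \S~\ref{section descent} we descend from a resolution of $S$ to $S$ itself, using that P-modifications cannot move in families.
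Theorem \ref{components} is proved in \S~\ref{section components}.

\subsection{Connections with other works}\label{connections}
Suppose first that $S$ is a smooth curve.
The method of studying a deformation through a canonical or log canonical modification of its total space goes back to \cite{KSB88}.
Koll\'ar applied it in higher dimensions when the special fiber is log terminal \cite{Kol21}, and when the general fiber is $\bQ$-Gorenstein \cite[Theorem 5.33]{Kol23}.
Without $\bQ$-Gorenstein assumptions, Chiecchio \cite{Chi13} and Sato--Takagi \cite{ST23} proved valuative forms of inversion of adjunction.
Tameness is a quantitative strengthening of their valuative conditions.

The existence of log canonical modifications of arbitrary normal varieties is tied to abundance and to the existence of minimal models, whose proofs have recently been announced \cite{OAI26a,OAI26b}.
Granting them, \S~\ref{section inversion} could be shortened to an argument along the lines of \cite[Theorem 5.33]{Kol23}.
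We do not use them.
Instead, we slightly lower the coefficients of some exceptional divisors, in the spirit of \cite{Hac14}.
In any case, the Minimal Model Program on $\cX$ does not by itself give flatness over a singular base, which is what Theorem \ref{components} needs.

A P-modification, with the crepant pull-back of a boundary $\Gamma$, is a local version of a $\bQ$-stable pair in the sense of Filipazzi and Inchiostro \cite{FI21}.
The idea that such models cannot vary, because they only extract divisors of negative discrepancy, is taken from \cite[\S~6]{ABIP23} and \cite[\S~6]{FI21}, where it is used to compare moduli spaces of stable pairs.
We use it in Lemma \ref{countable}, Lemma \ref{descent}, and Proposition \ref{finite}.

For some toric singularities, deformation spaces have been computed combinatorially; see \cite{Alt97,ACF20}.
We do not treat families with a horizontal boundary or with non-normal total space.

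\section{Preliminaries}\label{preliminaries}

\subsection{Terminology and conventions}
Schemes are separated and of finite type over $\bC$, apart from the evident localizations and completions.
Points need not be closed.
Our references for singularities of pairs are \cite{KM98,Kol13}, but $a(Q;X,\Delta)$ denotes the \emph{log} discrepancy of a prime divisor $Q$ over $X$.
We abbreviate (semi-)log canonical by (s)lc.
To \emph{shrink} a scheme around a closed subset is to replace it with an open neighborhood of that subset.

A scheme $X$ is \emph{demi-normal} if it is reduced, pure dimensional, $S_2$, and at worst nodal in codimension 1.
We denote its normalization by $\nu\colon\bar X\to X$, and divisors over $X$ are divisors over $\bar X$.
The normalization of the conductor in $\bar X$ carries an involution $\tau$ over $X$.
Two points of $\bar X$ are \emph{adjacent} if they are the images of $q$ and $\tau(q)$ for some $q$.
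Any two points in a fiber of $\nu$ are joined by a chain of adjacent points \cite[Proposition 5.3]{Kol13}.
We write $N(X)\subset X$ for the closed set where $K_X$ is not $\bQ$-Cartier.
It has codimension at least 2.

\subsection{Locally stable families}\label{families}
Let $\cX\to S$ be flat.
If one fiber is demi-normal, then so are all fibers after shrinking $\cX$ around it.
In this case $\omega_{\cX/S}^{[m]}$ is the push-forward of $\omega_{U/S}^{\otimes m}$, where $U\subset\cX$ is the locus where the fibers are Gorenstein.
If moreover $S$ and the generic fiber are normal, then $\cX$ is normal by Serre's criterion.

The family is \emph{locally stable} if its fibers are slc and every $\omega_{\cX/S}^{[m]}$, $m\in\mathbb{Z}$, is flat and commutes with base change.
A \emph{$\bQ$-Gorenstein deformation} is a locally stable one.

\begin{theorem}\label{stability}
\leavevmode
\begin{enumerate}
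\item \textup{\cite[Definition--Theorem 3.1]{Kol23}}
Over a reduced base, a flat family with slc fibers is locally stable if and only if $\omega_{\cX/S}^{[r]}$ is invertible for some $r>0$.
\item \textup{\cite[Theorem 4.54 and Corollary 4.45]{Kol23}}
Let $\cY\to S$ be a dominant morphism from a normal variety to a smooth one, and let $t_1,\dots,t_d$ be coordinates at $s\in S$.
Let $G\geq 0$ be a $\bQ$-Cartier $\bQ$-divisor such that $(\cY,\dv(t_1\cdots t_d)+G)$ is lc.
Then $\cY\to S$ is locally stable near $\cY_s$, and $(\cY_s,G|_{\cY_s})$ is slc.
\item \textup{\cite[Theorem 1.1]{KK23}}
Over any base, a flat family with slc fibers is locally stable if it is so outside a closed set that has codimension at least 3 in every fiber.
\end{enumerate}
\end{theorem}

\subsection{Results from the Minimal Model Program}

\begin{theorem}\label{mmp}
\leavevmode
\begin{enumerate}
\item \textup{\cite{Kaw07}}
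Let $Y$ be normal, let $H$ be a reduced divisor, and let $B\geq 0$ be a $\bQ$-divisor with no component in $H$ such that $K_Y+H+B$ is $\bQ$-Cartier.
If $(\bar H,\Diff_{\bar H}B)$ is lc at a point, then $(Y,H+B)$ is lc at its image.
\item \textup{\cite[Theorem 1.1]{HX13}}
Let $(V,\Theta)$ be a dlt pair with rational coefficients, projective over a normal quasi-projective variety $X$.
If it has a good minimal model over an open set whose preimage meets every stratum of $\lfloor\Theta\rfloor$, then it has one over $X$.
\item \textup{\cite[Theorem 1.2]{Fuj10}}
The relative log canonical algebra of a log smooth pair of dimension at most 4 with rational boundary is finitely generated.
\item \textup{\cite[Theorem 5.7.6]{Fuj17}}
Let $Y$ be lc, let $\pi\colon Y\to X$ be proper, and let $L$ be a $\bQ$-Cartier Weil divisor.
If $L-K_Y$ is $\pi$-nef, and is $\pi$-big on $Y$ and on every lc center, then $R^i\pi_*\cO_Y(L)=0$ for $i>0$.
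\end{enumerate}
\end{theorem}

The pointwise form of (1) follows from the usual one: separate the branches of $H$ in an \'etale neighborhood, and move all but one of them into $B$.

\subsection{Orders of vanishing}
Let $R$ be a normal domain of finite type and let $\fp\neq 0$ be a prime ideal.
We write $\ord_\fp$ for the $\fp R_\fp$-adic order.

\begin{theorem}\label{izumi}
\leavevmode
\begin{enumerate}
\item \textup{(Izumi, Rees; see \cite{HS01})}
If $Q$ is a divisor with center $V(\fp)$, there is $C>0$ such that $\ord_Q h\leq C\ord_\fp h$ for all $h\in R$.
\item \textup{\cite{Swa00}}
There is $k>0$ such that $\fp^{(km)}\subset\fp^m$ for all $m$.
Hence $\ord_Q h\geq\frac1k\ord_\fp h$ for all $h\in R$ and all divisors $Q$ whose center lies in $V(\fp)$.
\end{enumerate}
\end{theorem}

Both results apply because the local rings of $R$ are analytically irreducible.
The last assertion follows by applying the inclusion to $h^k$.

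\subsection{Tame pairs}
For a rational $m$-canonical form $\sigma$, with $m\geq 1$, and a prime divisor $Q$, we set
\[
A_Q(\sigma)=1+\frac1m\ord_Q\sigma,
\]
where the order is computed on a smooth model containing $Q$.
Note that $A_Q(\sigma^k)=A_Q(\sigma)$.
If $K_X+\Delta$ is $\bQ$-Cartier and $\sigma$ is a section of $\omega_X^{[m]}(m\Delta)$, then $A_Q(\sigma)\geq a(Q;X,\Delta)$.
Equality holds if $\sigma$ generates this sheaf at some point of the center of $Q$.

\begin{definition}
Let $V$ be normal and let $Z\subset V$ be closed and nowhere dense.
Let $\Sigma$ be a set of rational pluricanonical forms whose poles on $V$ lie in one fixed divisor.
We say that $\Sigma$ has a \emph{gap along $Z$} if there is $\epsilon>0$ such that, for all $\sigma\in\Sigma$, we have $A_Q(\sigma)\geq 0$ for every divisor $Q$ over $V$, and $A_Q(\sigma)\geq\epsilon$ if the center of $Q$ lies in $Z$.
\end{definition}

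\begin{lemma}\label{gap}
Assume that $\Sigma$ has a gap along $Z=V(\fz)$.
Then there is a rational number $\delta\in(0,1)$ such that $A_Q(\sigma)\geq\delta\ord_Q\fz$ for all $\sigma\in\Sigma$ and all $Q$.
\end{lemma}

\begin{proof}
Take a resolution $V'\to V$ with $\fz\cO_{V'}=\cO_{V'}(-G)$, and with a reduced snc divisor $F$ that supports $G$ and the poles of every $\sigma\in\Sigma$.
For small $\delta$, the inequality holds when $Q$ is one of the finitely many components of $F$.
So, if $\sigma$ has degree $m$, then $\dv(\sigma)+mF\geq m\delta G$ on $V'$.
For any $Q$, this gives
\[
A_Q(\sigma)=a(Q;V',F)+\tfrac1m\ord_Q(\dv(\sigma)+mF)\geq\delta\ord_Q\fz.\qedhere
\]
\end{proof}

\begin{definition}
Let $X$ be demi-normal and let $\Delta\geq 0$ be a Cartier divisor.
The pair $(X,\Delta)$ is \emph{tame} if, for every affine open $U\subset X$, the sections of the sheaves $\omega_U^{[m]}(m\Delta)$, $m\geq 1$, viewed on $\bar U$, have a gap along $\nu^{-1}(N(U))$.
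\end{definition}

It is enough to check this on one affine cover.
A tame pair is slc away from $N(X)$.

\begin{lemma}\label{tame}
If $X$ is slc or of lc type, then $(X,0)$ is tame.
\end{lemma}

\begin{proof}
The slc case is clear, as $N(X)=\emptyset$.
Otherwise, we may assume that $X$ is affine, that $(X,\Gamma)$ is lc, and that $r\Gamma$ is integral with $\omega_X^{[r]}(r\Gamma)$ generated by a form $\eta$.
For a section $\sigma$ of $\omega_X^{[m]}$, write $\sigma^r=h\eta^m$.
Then $h$ is regular, it vanishes to order at least $m$ along each component of $\Gamma$, and
\[
A_Q(\sigma)=a(Q;X,\Gamma)+\tfrac1{rm}\ord_Q h\geq\tfrac1{rm}\ord_Q h.
\]
As $N(X)$ lies in the support of $\Gamma$, Theorem \ref{izumi}(2) gives the gap.
\end{proof}

\subsection{P-modifications}

\begin{definition}\label{def P}
A \emph{P-modification} of a demi-normal scheme $X$ is a projective morphism $\pi\colon Y\to X$ such that:
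\begin{enumerate}
\item $Y$ is slc and $K_Y$ is $\pi$-ample; and
\item $\pi$ is an isomorphism over an open set whose complement has codimension at least 2, and whose preimage contains the generic points of $Y$ and of its conductor.
\end{enumerate}
We identify P-modifications that are isomorphic over $X$.
\end{definition}

The name comes from \cite{KSB88,Kol91}, but we do not require $Y$ to be smoothable.
By (2) and the $S_2$ property, $\pi_*\omega_Y^{[m]}$ is the subsheaf of $\omega_X^{[m]}$ of forms that are regular along the exceptional divisors of $\pi$.
By (1), we have $Y=\Proj_X\bigoplus_{m\geq 0}\pi_*\omega_Y^{[m]}$.
Thus $Y$ is determined by its finite set of exceptional divisors.

\begin{lemma}\label{countable}
If $X$ is slc or of lc type, it has at most countably many P-modifications.
If $X$ is of klt type, it has finitely many, and they are klt.
\end{lemma}

\begin{proof}
Passing to a finite open cover, we may assume that $X$ is affine and $(X,\Gamma)$ is slc.
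Let $E$ be an exceptional divisor of a P-modification $Y$.
For $m$ large and divisible, $\omega_Y^{[m]}(E)$ is globally generated.
So some section $\sigma$ of $\omega_X^{[m]}$ has a pole along $E$, and
\begin{equation}\label{negative}
a(E;X,\Gamma)\leq A_E(\sigma)<1.
\end{equation}
Take a log resolution $V\to\bar X$, and let $F$ be a reduced snc divisor supporting the crepant pull-back of the boundary.
Then $a(E;V,F)\leq a(E;X,\Gamma)<1$.
As $a(E;V,F)$ is a non-negative integer, it is zero.
Hence $E$ is obtained from $(V,F)$ by repeatedly blowing up strata, and there are countably many such divisors.

If $(X,\Gamma)$ is klt, only finitely many divisors satisfy \eqref{negative}, by \cite[Proposition 2.36]{KM98}.
Moreover, $\omega_Y^{[m]}$ is generated by sections of $\omega_X^{[m]}$, so $a(Q;Y,0)\geq a(Q;X,\Gamma)>0$ for all $Q$.
\end{proof}

By \eqref{negative}, a P-modification is an isomorphism over the smooth locus of $X$.

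\section{Inversion of adjunction}\label{section inversion}

This section is devoted to the following statement.

\begin{theorem}\label{inversion}
Let $X$ be a normal variety, and let $H$ and $\Delta$ be effective Cartier divisors with $H+\Delta$ reduced.
Assume that $H$ is demi-normal and $(H,\Delta|_H)$ is tame.
After shrinking $X$ around $H$, the following hold:
\begin{enumerate}
\item $\bigoplus_{m\geq 0}\omega_X^{[m]}$ is finitely generated, so that its Proj is a small modification $\pi\colon Y\to X$ with $K_Y$ $\pi$-ample;
\item $(Y,\pi^*(H+\Delta))$ is lc, and none of its lc centers maps into $N(X)$; and
\item $(X,H+\Delta)$ is tame.
\end{enumerate}
\end{theorem}

The statement is local, so in the rest of this section $X$ is affine and $H=\dv(t)$.

\begin{notation}\label{restriction}
Set $M_m=H^0(X,\omega_X^{[m]}(mH+m\Delta))$.
Since $X$ is Gorenstein at the codimension 1 points of $H$, the Poincar\'e residue gives a map
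\[
M_m/tM_m\to H^0(H,\omega_H^{[m]}(m\Delta|_H)),\qquad\sigma\mapsto\sigma|_H.
\]
It is injective, because $M_m$ is $S_2$ and so $M_m/tM_m$ has no embedded points.
By Nakayama's lemma, we obtain:
\begin{equation}\label{nakayama}
\text{if $\sigma|_H$ generates $\omega_H^{[m]}(m\Delta|_H)$ at $z\in H$, then $z\notin N(X)$.}
\end{equation}
Let $Z\subset X$ be the union of $N(X)$ and of the non-lc locus of $(X\setminus N(X),H+\Delta)$, and let $\fz$ be its ideal.
It is closed of codimension at least 2.
By tameness and Theorem \ref{mmp}(1), we have $Z\cap H=N(X)\cap H$.
We denote by $\bar Z\subset\bar H$ the preimage of $Z$.
\end{notation}

\begin{notation}\label{models}
Take a projective log resolution $\mu\colon V\to X$ of $H+\Delta$ and $\fz$.
Let $F$ be the reduced divisor $\mu^{-1}(Z)$.
Let $\Theta$ be the sum of the strict transform of $H+\Delta$ and of the exceptional divisors not in $F$.
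For rational $c\in(0,1]$, let $\pi_c\colon Y_c\to X$ be the log canonical model of $(V,\Theta+cF)$ over $X$, if it exists.

Over $X\setminus Z$, the divisor $K_V+\Theta-\mu^*(K_X+H+\Delta)$ is effective and exceptional.
So a good minimal model exists over $X\setminus Z$ \cite[Theorem 3.5]{Bir12}, and the log canonical model there is $X\setminus Z$ itself.
No stratum of $\Theta$ lies in $F$, so $Y_c$ exists for $c<1$ by Theorem \ref{mmp}(2).
If $\dim X=3$, then $Y_1$ exists as well, by Theorem \ref{mmp}(3).

Let $H_c$, $\Delta_c$, and $E_c$ be the strict transforms of $H$, $\Delta$, and $F$ on $Y_c$.
Then $\pi_c$ is an isomorphism over $X\setminus Z$, its reduced exceptional divisor is $E_c$, and
\[
L_c=K_{Y_c}+H_c+\Delta_c+cE_c
\]
is ample.
For $m$ divisible enough, $mL_c$ is Cartier and globally generated, and its sections belong to $M_m$.
\end{notation}

We want to show that $E_c$ misses $H_c$ when $c$ is close to 1.
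The next lemma reduces this to an estimate on $H$ that is uniform in $c$.

\begin{lemma}\label{avoid}
Let $\bar y\in\bar H_c$ be a point with image $y\in Y_c$, and let $\sigma_0$ be a section of $m_0L_c$ that generates it at $y$.
Let $\delta\in(0,1]$ be rational, and assume that $A_Q(\sigma_0|_H)\geq\delta\ord_Q\fz$ for every divisor $Q$ over $\bar H_c$ whose center contains $\bar y$.
Then
\[
a(P;Y_c,H_c+\Delta_c+cE_c)\geq\delta\ord_P\fz
\]
for every divisor $P$ over $Y_c$ whose center contains $y$.
In particular, if $1-c<\delta$, then $y\notin E_c$.
\end{lemma}

\begin{proof}
By adjunction, write $L_c|_{\bar H_c}=K_{\bar H_c}+B$.
The residue $\sigma_0|_H$ generates $m_0(K_{\bar H_c}+B)$ at $\bar y$.
So our assumption reads $a(Q;\bar H_c,B)\geq\delta\ord_Q\fz$.
Let $G\subset Y_c$ be the divisor of a general linear combination of generators of $\fz$.
By Bertini's theorem on a log resolution, $(\bar H_c,B+\delta G|_{\bar H_c})$ is lc at $\bar y$.
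By Theorem \ref{mmp}(1), $(Y_c,H_c+\Delta_c+cE_c+\delta G)$ is lc at $y$, which gives the inequality.
Finally, a component $P$ of $E_c$ has log discrepancy $1-c$ and satisfies $\ord_P\fz\geq 1$.
\end{proof}

We first prove the estimate where $H$ is $\bQ$-Gorenstein.

\begin{notation}\label{linear}
Until the end of Proposition \ref{key}, assume that $\omega_H^{[r]}(r\Delta|_H)$ is generated by a form $\eta$.
Then $(H,\Delta|_H)$ is slc.
For $m$ divisible by $r$ and $\sigma\in M_m$, write $\sigma|_H=h_\sigma\eta^{m/r}$.
The regular function $h_\sigma$ vanishes on $Z\cap H$ by \eqref{nakayama}, and
\begin{equation}\label{estimate}
A_Q(\sigma|_H)\geq\tfrac1m\ord_Q h_\sigma
\end{equation}
for every divisor $Q$ over $H$.
We call a point $p\in\bar Z$ \emph{linear} if there is $\epsilon>0$ such that $\ord_p h_\sigma\geq\epsilon m$ for all such $m$ and $\sigma$.
\end{notation}

\begin{lemma}\label{criterion}
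Let $p\in\bar Z$.
Assume that, for some $c$, there is a point $\bar y\in\bar H_c$ over $p$ whose image $y\in Y_c$ is not in $E_c$.
Then $p$ is linear.
\end{lemma}

\begin{proof}
Choose a section $\sigma_0$ of $m_0L_c$ that generates it at $y$, with $m_0$ divisible by $r$.
Choose a divisor $Q$ whose center on $\bar H_c$ is the closure of $\bar y$.
Its center on $\bar H$ is the closure of $p$, so $\ord_Q h_{\sigma_0}\geq 1$.

No exceptional divisor of $\pi_c$ passes through $y$.
Hence, for every $\sigma\in M_m$, the rational function $\sigma^{m_0}/\sigma_0^m$ is regular at $y$.
Restricting it to $H_c$, we get $m_0\ord_Q h_\sigma\geq m\ord_Q h_{\sigma_0}\geq m$.
We conclude by Theorem \ref{izumi}(1).
\end{proof}

\begin{lemma}\label{codim two}
Every generic point $z$ of $Z\cap H$ has codimension 2 in $H$.
\end{lemma}

\begin{proof}
The codimension is at least 2, since $X$ is Gorenstein wherever $H$ is.
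Suppose it is at least 3, and shrink $X$ to an affine neighborhood of $z$ in which $Z\cap H$ is the closure of $z$.
By Theorem \ref{stability}(2), the flat morphism $t\colon X\to\mathbb{A}^1$ is locally stable near $H\setminus Z$.
By Theorem \ref{stability}(3), its base change $kH\to\Spec\bC[t]/(t^k)$ is locally stable everywhere, for every $k$.
Hence $\eta$ lifts to each $kH$.

Let $U$ be the punctured spectrum of $\cO_{X,z}$, and let $M$ be the localization of $M_r$ at $z$.
The lifts give sections $\eta_k\in H^0(U,M/t^kM)$ that reduce to $\eta$.
The connecting maps
\[
\partial_k\colon H^0(U,M/t^kM)\to H^1(U,M)=H^2_z(M)
\]
satisfy $\partial_1(\eta)=t^{k-1}\partial_k(\eta_k)$.
As $M$ is reflexive and $\dim\cO_{X,z}\geq 3$, the module $H^2_z(M)$ has finite length by Grothendieck's finiteness theorem \cite[Exp.~VIII]{SGA2}.
Taking $k$ large, we get $\partial_1(\eta)=0$.
So $\eta$ lifts to $M$, contradicting \eqref{nakayama}.
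\end{proof}

\begin{proposition}\label{key}
In the setting of Notation \ref{linear}, the forms $\sigma|_H$, for $\sigma\in M_m$ and $m\geq 1$, have a gap along $\bar Z$.
\end{proposition}

\begin{proof}
We divide the proof into three steps.

{\bf Step 1:} We reduce to showing that the generic points of $\bar Z$ are linear.

Let $\bar U\subset\bar H$ be the complement of those components of $\bar Z$ whose generic point is not linear.
By \eqref{estimate} and Theorem \ref{izumi}(2), our forms have a gap along $\bar Z\cap\bar U$ on $\bar U$.
So it suffices to prove that $\bar U=\bar H$.

{\bf Step 2:} We show that every point $p\in\bar H$ over a generic point $z$ of $Z\cap H$ is linear.

By Lemma \ref{codim two}, $z$ has codimension 3 in $X$.
Choose a morphism $X\to\mathbb{A}^{\dim X-3}$ sending $z$ to the generic point.
Its geometric generic fiber is a threefold over a field isomorphic to $\bC$, and it is a limit of schemes \'etale over $X$.
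Passing to it preserves our hypotheses, the pluricanonical sheaves, and the order $\ord_p$.
So we may assume that $\dim X=3$, and then $Y_1$ exists.

Pick $\bar y\in\bar H_1$ over $p$, with image $y$, and a section $\sigma_0$ of $m_0L_1$ that generates it at $y$, with $m_0$ divisible by $r$.
Some power $h_{\sigma_0}^e$ lies in $\fz\cO_H$.
By \eqref{estimate}, Lemma \ref{avoid} applies with $c=1$ and $\delta=1/(em_0)$.
Thus $y\notin E_1$, and $p$ is linear by Lemma \ref{criterion}.
If $H$ is normal, this ends the proof.

{\bf Step 3:} We propagate linearity across the conductor.

Suppose that some generic point $p$ of $\bar Z$ is not linear.
Choose one whose closure has maximal dimension, and set $z=\nu(p)$.
By maximality, a point of $\nu^{-1}(z)$ that is not a generic point of $\bar Z$ lies in $\bar U$.
Such a point exists by going up, since $z$ is not a generic point of $Z\cap H$ by Step 2.
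As $p\notin\bar U$, there are adjacent points $p_1,p_2\in\nu^{-1}(z)$ with $p_1\in\bar U$ and $p_2\notin\bar U$.
Then $p_2$ is a generic point of $\bar Z$, and it is not linear.

Let $\delta$ be given by Lemma \ref{gap} on $\bar U$, and fix $c<1$ with $1-c<\delta$.
Write $p_1$ and $p_2$ as the images of $q$ and $\tau(q)$.
Choose a valuation on the normalized conductor with center $q$, and consider also its transform by $\tau$.
Since $\pi_c$ is an isomorphism over the generic points of the conductor, these two valuations have centers $\bar y_1,\bar y_2\in\bar H_c$.
These points lie over $p_1$ and $p_2$, and they have the same image $y\in Y_c$.
By Lemma \ref{avoid} applied to $\bar y_1$, we have $y\notin E_c$.
By Lemma \ref{criterion} applied to $\bar y_2$, the point $p_2$ is linear, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inversion}]
We claim that the forms $\sigma|_H$, for $\sigma\in M_m$ and $m\geq 1$, have a gap along $\bar Z$.
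For divisors whose center lies in $N(H)$, the required bound holds since $(H,\Delta|_H)$ is tame.
For the others, cover $H\setminus N(H)$ by finitely many affine open subsets of $X$ on which Proposition \ref{key} applies.

Let $\delta$ be given by Lemma \ref{gap}, and fix $c<1$ with $1-c<\delta$.
Then Lemma \ref{avoid} applies at every point of $\bar H_c$, so $E_c\cap H_c=\emptyset$.
The divisor $\pi_c^{-1}(H)$ is the union of $H_c$ and of some components of $E_c$.
The fibers of $\pi_c$ over $H$ are connected and meet $H_c$, so $\pi_c^{-1}(H)=H_c$.
Since $\pi_c$ is proper, we can shrink $X$ around $H$ so that $E_c=0$ and the inequality of Lemma \ref{avoid} holds on all of $Y=Y_c$.

Now $\pi=\pi_c$ is small and $K_Y=L_c-\pi^*(H+\Delta)$ is $\pi$-ample, which gives (1).
For every divisor $P$ over $X$ and every local section $\sigma$ of $\omega_X^{[m]}(mH+m\Delta)$ at its center, we have
\[
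A_P(\sigma)\geq a(P;Y,\pi^*(H+\Delta))\geq\delta\ord_P\fz.
\]
As $N(X)\subset Z$, this gives (2) and (3).
\end{proof}

\section{Families over a smooth base}\label{section smooth}

We now apply Theorem \ref{inversion} once for each coordinate on the base.

\begin{proposition}\label{smooth}
Theorem \ref{main} holds if $S$ is smooth.
\end{proposition}

\begin{proof}
We shrink $\cX$ around $X$ freely; in particular, all fibers are demi-normal.
The statement is local on $\cX$.
We may assume that $d=\dim S\geq 1$, since for $d=0$ we can take the product with a line.

{\bf Step 1:} We construct $\cY$.

The fibers over a dense open set $S^\circ\subset S$ are normal.
Choose general coordinates $t_1,\dots,t_d$ at $s$, and set $S_k=V(t_{k+1},\dots,t_d)$.
After shrinking $S$, each $S_k$ is smooth and irreducible, and it meets $S^\circ$ if $k\geq 1$.
By \S~\ref{families}, $X_k=f^{-1}(S_k)$ is normal for $k\geq 1$, and the divisor $\Delta_k=\dv(t_1\cdots t_k)$ on $X_k$ is reduced.

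The pair $(X_0,\Delta_0)=(X,0)$ is tame by Lemma \ref{tame}.
If $(X_{k-1},\Delta_{k-1})$ is tame, we apply Theorem \ref{inversion} to $X_k$, with $H=\dv(t_k)$ and $\Delta=\dv(t_1\cdots t_{k-1})$.
It shows that $(X_k,\Delta_k)$ is tame near $X$.
For $k=d$, it also shows that $\cR$ is finitely generated, that $\Pi\colon\cY\to\cX$ is small, and that $(\cY,\dv(t_1\cdots t_d))$ is lc with no lc center mapping into $N(\cX)$.

{\bf Step 2:} We identify the special fiber.

Choose an effective Cartier divisor $G$ on $\cX$ that contains $N(\cX)$, but not the image of any of these lc centers.
For $0<\epsilon\ll 1$, the pair $(\cY,\dv(t_1\cdots t_d)+\epsilon\Pi^*G)$ is lc.
By Theorem \ref{stability}(2), after shrinking $\cX$, the family $\cY\to S$ is locally stable and $(Y,\epsilon\Pi^*G|_Y)$ is slc.
So no generic point of $Y$ or of its conductor maps into $N(\cX)$.
Moreover, $\Pi$ is an isomorphism away from $N(\cX)$, and $N(\cX)\cap X$ has codimension at least 2 in $X$.
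Thus $Y\to X$ is a P-modification.

{\bf Step 3:} We prove flatness.

The morphism $\Pi$ is birational on every lc center of $\cY$.
So Theorem \ref{mmp}(4) gives $R^i\Pi_*\omega_{\cY/S}^{[m]}=0$ for $i>0$ and $m\geq 1$.
Hence, over an affine open subset of $\cX$, a \v{C}ech complex of $\omega_{\cY/S}^{[m]}$ is a finite right resolution of $\Pi_*\omega_{\cY/S}^{[m]}=\omega_{\cX/S}^{[m]}$ by modules that are flat over $S$.
It follows that $\omega_{\cX/S}^{[m]}$ is flat and that the push-forward commutes with base change.
In particular, $\omega_{\cX/S}^{[m]}|_X=\pi_*\omega_Y^{[m]}$.
The case $m=0$ is clear.
\end{proof}

\section{Descent to a normal base}\label{section descent}

In this section we finish the proof of Theorem \ref{main}.
As $\cX\to S$ need not be proper, there is no Hilbert scheme to which one could apply the rigidity lemma.
The following statement replaces it.

\begin{lemma}\label{descent}
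Let $g\colon S'\to S$ be a projective birational morphism of normal varieties, let $s\in S$ be a closed point, and set $T=g^{-1}(s)_{\mathrm{red}}$.
Let $\cX\to S$ be flat with fiber $X$ over $s$, and write $g\colon\cX'=\cX\times_S S'\to\cX$ also for the projection.
Let $I'\subset\cO_{\cX'}$ be an ideal such that $\cQ=\cO_{\cX'}/I'$ is flat over $S'$.
Assume that the ideals $I'_u\subset\cO_X$, for closed points $u\in T$, take at most countably many values.

Set $I=g_*I'\subset\cO_\cX$.
After shrinking $\cX$ around $X$, the sheaf $\cO_\cX/I$ is flat over $S$ and $I'=I\cO_{\cX'}$.
\end{lemma}

\begin{proof}
We may assume that $S=\Spec B$ and $\cX=\Spec R$.
By flat base change, $g_*\cO_{\cX'}=\cO_\cX$.

{\bf Step 1:} We show that $\cQ$ is constant along $T$.

Let $T_1$ be an irreducible component of $T$.
As $\bC$ is uncountable, there is an ideal $J\subset\cO_X$ such that $I'_u=J$ for a dense set of closed points $u\in T_1$.
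On $X\times T_1$, consider the surjections from $\cO/I'\cO$ and from $\cO/J\cO$ to $\cO/(I'\cO+J\cO)$.
By generic flatness of the target, their kernels vanish on the fibers over a dense set of points.
So the supports of the kernels do not dominate $T_1$.
Since the sources are flat over $T_1$, the kernels are zero.
Thus $I'\cO=J\cO$ on $X\times T_1$.

As $T$ is connected, $J$ is the same for all components $T_j$.
As $\cO_T\to\bigoplus_j\cO_{T_j}$ is injective, a flat quotient of $\cO_{X\times T}$ is determined by its restrictions over the $T_j$.
Hence $\cQ|_{X\times T}=(\cO_X/J)\otimes_\bC\cO_T$.

{\bf Step 2:} We descend $\cQ$ formally.

Let $\fm\subset B$ be the ideal of $s$, and denote $\fm$-adic completions by hats.
Let $S'_k\subset S'$ be defined by $\fm^k$.
We view $\cQ_k=\cQ/\fm^k\cQ$ as a flat quasi-coherent module on $S'_k$.
Choose elements $e_i\in R$ that lift a $\bC$-basis of $H^0(\cO_X/J)$.
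The map $\bigoplus_i\cO_{S'_k}e_i\to\cQ_k$ is an isomorphism modulo a nilpotent ideal by Step 1, and its target is flat.
So it is an isomorphism, and
\[
H^0(\cQ_k)=\textstyle\bigoplus_i H^0(\cO_{S'_k})e_i.
\]

By the theorem on formal functions, $\widehat B\to\varprojlim H^0(\cO_{S'_k})$ is an isomorphism of topological rings.
Hence $\varprojlim H^0(\cQ_k)$ consists of the sums $\sum b_ie_i$ with $b_i\in\widehat B$ tending to zero.
That is, it is the completion $\widehat F$ of $F=\bigoplus_i Be_i$.
The theorem on formal functions for $\cX'\to\cX$ identifies the same limit with $H^0(\cQ)^\wedge$.
So the composition
\[
\widehat F\to(R/I)^\wedge\to H^0(\cQ)^\wedge
\]
is bijective.
The second map is injective, since $R/I\to H^0(\cQ)$ is an injection of finite $R$-modules.
Therefore $\widehat F\cong(R/I)^\wedge$.

{\bf Step 3:} We conclude.

By Step 2, $R/(I+\fm^kR)$ is free over $B/\fm^k$ with basis $\{e_i\}$, for every $k$.
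By the local criterion of flatness, $\cO_\cX/I$ is flat over $S$ along $X$.
The case $k=1$ shows that the inclusion $I\cO_X\subset J$ is an equality.
So the surjection $\cO_{\cX'}/I\cO_{\cX'}\to\cQ$ is an isomorphism on the fibers over $T$.
As $\cQ$ is flat, its kernel vanishes along $X\times T$ by Nakayama's lemma.
The claim follows, since flatness is open and $g$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\cX$ is affine with demi-normal fibers.
Let $g\colon S'\to S$ be a projective resolution, and use the notation of Lemma \ref{descent}.
By \S~\ref{families}, $\cX'$ is a normal variety.
Let $\cR'$ be its relative canonical algebra over $S'$.
We apply Proposition \ref{smooth} at every closed point of $T$.
Since $g$ is proper, after shrinking $\cX$, the algebra $\cR'$ is finitely generated and flat over $S'$, and $\cY'=\Proj\cR'\to S'$ is locally stable.
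The fibers $\pi_u\colon Y_u\to X$ over closed points $u\in T$ are P-modifications.
By the projection formula on the locus where the fibers are Gorenstein, $g_*\cR'=\cR$.

{\bf Step 1:} We descend one graded piece at a time.

Fix $m\geq 1$.
Choose a section of $\omega_{\cX/S}^{[-m]}$ that generates this sheaf at the generic points of $X$.
It identifies $\cR_m$ and $\cR'_m$ with ideals $I\subset\cO_\cX$ and $I'\subset\cO_{\cX'}$ such that $I=g_*I'$.
Over a closed point $u\in T$, the map $\cR'_m\to\cO_{\cX'}$ restricts to the composition
\[
(\pi_u)_*\omega_{Y_u}^{[m]}\subset\omega_X^{[m]}\to\cO_X,
\]
which is injective.
So $\cO_{\cX'}/I'$ is flat over $S'$ near $X\times T$, and $I'_u$ depends only on the P-modification $Y_u$.
By Lemma \ref{countable}, we can apply Lemma \ref{descent}.
Thus $\cR_m$ is flat over $S$ and $g^*\cR_m\to\cR'_m$ is surjective, over a neighborhood of $X$ that may depend on $m$.

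{\bf Step 2:} We find a neighborhood that works for all $m$.

Suppose $\cR'$ is generated in degrees at most $m_0$.
Shrink $\cX$ so that Step 1 applies for $m\leq m_0$, and set $\mathcal A=\Sym(\bigoplus_{m=1}^{m_0}\cR_m)$.
Then $g^*\mathcal A\to\cR'$ is surjective, so $\Spec_{\cX'}\cR'\to\Spec_\cX\mathcal A$ is proper.
Hence $\cR=g_*\cR'$ is a finite $\mathcal A$-module, and so it is a finitely generated algebra.

The non-flat locus of $\Spec_\cX\cR\to S$ is closed and $\mathbb{G}_m$-invariant.
Its image in $\cX$ is therefore its intersection with the zero section, which is closed.
By Step 1, this image misses $X$.
Removing it, we obtain (1).

{\bf Step 3:} We prove (2) and (3).

The surjection $g^*\cR\to\cR'$ has a flat source, and it is an isomorphism over the generic point of $S'$.
So it is an isomorphism, and $\cY\times_S S'=\cY'$.
Then (3) follows from the same statement for $\cX'$, and $\cY\to S$ is flat with slc fibers.
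By \cite[Lemma 6.2]{KM98}, $\cY$ is normal and $\cY\to\cX$ is small.
For $r$ divisible enough, the reflexive sheaf $\omega_{\cY/S}^{[r]}$ agrees in codimension 1 with the line bundle $\cO_\cY(r)$, so it is invertible.
Now (2) follows from Theorem \ref{stability}(1).
\end{proof}

\begin{corollary}\label{cor toric}
In Theorem \ref{main}, assume that $X$ is of klt type.
Then every action of a connected algebraic group on $X$ lifts to $Y$.
In particular, a flat degeneration of smooth projective varieties to a normal toric variety, over a normal base, can be replaced with a $\bQ$-Gorenstein toric degeneration over the same base.
\end{corollary}

\begin{proof}
The group permutes the P-modifications of $X$, which form a finite set by Lemma \ref{countable}.
It has no proper subgroup of finite index, so it preserves each $\pi_*\omega_Y^{[m]}\subset\omega_X^{[m]}$, and thus it acts on $Y$.
For the last claim, note that toric varieties are of klt type, and that $\cY\to\cX$ is an isomorphism over the smooth fibers.
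\end{proof}

\section{Components of the deformation space}\label{section components}

Here we deduce Theorem \ref{components} from Theorem \ref{main}.
We represent the singularity by an affine variety $X$ that is smooth away from $x$ and has a boundary $\Gamma$ with $(X,\Gamma)$ lc.
By \cite{Elk73}, we can choose the representative so that its miniversal deformation is the completion of a flat affine family $f\colon\cX\to S$ at a point $s$.
Thus $\Def(X)=\Spec\widehat{\cO}_{S,s}$.
The completion at $x$ of the non-smooth locus of $f$ is finite over $\Def(X)$, and its image is the \emph{discriminant}.
Irreducible components carry the reduced structure.
An \emph{arc} is a local morphism from $\Spec\bC[[t]]$, and we set $A_k=\bC[t]/(t^k)$.

\begin{definition}\label{def DY}
Let $\pi\colon Y\to X$ be a P-modification.
For a local Artin $\bC$-algebra $A$, let $D_Y(A)$ be the set of isomorphism classes of the following data:
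\begin{itemize}
\item a morphism $\Spec A\to\Def(X)$;
\item a locally stable deformation $Y_A$ of $Y$ over $A$; and
\item an $A$-morphism $Y_A\to\cX\times_S\Spec A$ extending $\pi$.
\end{itemize}
\end{definition}

Locally stable deformations of $Y$ are the same as flat deformations of its canonical covering stack $\mathfrak Y$ \cite[\S~5]{AH11}, so they glue over fiber products of Artin rings.
The data above have no automorphisms, since $\pi$ is birational.
The kernel of the tangent map of $D_Y\to\Def(X)$ is $\operatorname{Ext}^1(\mathbb{L}_{\mathfrak Y/X},\cO_{\mathfrak Y})$.
It is finite dimensional, because $\mathfrak Y\to X$ is proper and is an isomorphism away from $x$.
By Schlessinger's criterion, the functor is pro-represented by a complete Noetherian local ring, and we write $D_Y$ also for its spectrum.

\begin{proposition}\label{finite}
The morphism $D_Y\to\Def(X)$ is finite.
\end{proposition}

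\begin{proof}
As both rings are complete, it suffices to show that every arc in the closed fiber is constant.
Such an arc is a compatible system of locally stable deformations $Y_k\to X\times\Spec A_k$.

{\bf Step 1:} We algebraize the system.

Let $X^c$ be a projective compactification of $X$ that is smooth away from $x$.
Gluing with the trivial deformation of $X^c\setminus\{x\}$, we extend $Y_k$ to $Y^c_k\to X^c\times\Spec A_k$.
Let $r$ be the index of $K_Y$.
The line bundles $\omega_{Y^c_k/A_k}^{[r]}$ are compatible and ample over $X^c$.
By Grothendieck's existence theorem, the system comes from a normal scheme $\cY$, flat and projective over $\bC[[t]]$, with a morphism $\Pi\colon\cY\to X^c\times\Spec\bC[[t]]$ and a $\Pi$-ample line bundle $\cL$.

The locus over which $\Pi$ is not an isomorphism meets the closed fiber only at $x$, so it is finite over $\bC[[t]]$.
The natural maps $(\Omega^n_{Y^c_k/A_k})^{\otimes r}\to\omega_{Y^c_k/A_k}^{[r]}$ also algebraize.
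The resulting map is an isomorphism in codimension 1 on the closed fiber, hence on $\cY$.
Thus $\cL=\omega_{\cY/\bC[[t]]}^{[r]}$.

{\bf Step 2:} We show that $\cY$ is a product.

Set $K=\bC((t))$.
The proof of \eqref{negative} applies to $\cY_K\to X^c_K$.
So its exceptional divisors are obtained by blowing up strata of $(V,F)_K$, where $(V,F)$ is as in Lemma \ref{countable}.
In particular, they are base changes of divisors $E_1,\dots,E_l$ over $X$.
Let $J_m\subset\omega_{X^c}^{[m]}$ be the subsheaf of forms that are regular along all the $E_j$.

For $m$ divisible by $r$, the subsheaves $\Pi_*\cL^{m/r}$ and $J_m\otimes\bC[[t]]$ of $\omega_{X^c}^{[m]}\otimes\bC[[t]]$ agree over $K$.
Both quotients have no $t$-torsion: for the first one, this holds since the reduction of $\Pi_*\cL^{m/r}$ modulo $t$ injects into $\pi_*\omega_{Y^c_1}^{[m]}\subset\omega_{X^c}^{[m]}$.
So the two subsheaves are equal.
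Taking Proj, we see that $\cY$ is the trivial deformation over $X^c$, and the arc is constant.
\end{proof}

\begin{lemma}\label{unique}
An arc $\gamma$ in $\Def(X)$ that is not contained in the discriminant has at most one lift to $\bigsqcup_Y D_Y$.
\end{lemma}

\begin{proof}
Let $X_k$ be the deformation over $A_k$ induced by $\gamma$, and set $\widehat\cX=\Spec\varprojlim H^0(\cO_{X_k})$.
This is a normal scheme whose closed points lie in $X$.
By the assumption on $\gamma$, the pull-back $\Omega$ of $\Omega^n_{\cX/S}$ to $\widehat\cX$ is invertible on $U=\widehat\cX\setminus\{x\}$.

Consider a lift of $\gamma$ to $D_Y$, given by morphisms $Y_k\to X_k$, and let $r$ be a multiple of the index of $K_Y$.
As above, the lift algebraizes to a projective birational morphism $\Pi\colon\widehat\cY\to\widehat\cX$ from a normal scheme, with a $\Pi$-ample line bundle $\cL$.
The pull-back maps from $(\Omega^n_{X_k/A_k})^{\otimes r}$ to $\omega_{Y_k/A_k}^{[r]}$ algebraize to a map $\Pi^*\Omega^{\otimes r}\to\cL$, which is an isomorphism over a neighborhood of $X\setminus\{x\}$.

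Over $U$, we can therefore write $\cL=\Pi^*\Omega^{\otimes r}(E)$, with $E$ an effective Cartier divisor.
The closure of $\Pi(E)$ meets $X$ at most in $x$, so it has codimension at least $n\geq 2$.
Hence $\Pi_*\cO(jE)=\cO_U$ for all $j\geq 0$.
Since $E$ is $\Pi$-ample, this forces $\Pi$ to be an isomorphism over $U$, and $E=0$.
As $\Pi^{-1}(x)=\pi^{-1}(x)$ has codimension at least 2 in $\widehat\cY$, we get
\[
\widehat\cY=\Proj\textstyle\bigoplus_{j\geq 0}H^0(U,\Omega^{\otimes rj}).
\]
The right-hand side depends only on $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{components}]
Part (1) is Proposition \ref{finite}.

{\bf Step 1:} We prove (2).

Let $S^\nu$ be the normalization of $S_{\mathrm{red}}$.
A component $W$ of $\Def(X)$ corresponds to a point $w\in S^\nu$ over $s$, and its normalization is $W^\nu=\Spec\widehat\cO_{S^\nu,w}$.
The total space of $\cX\times_S S^\nu\to S^\nu$ is normal near the fiber over $w$, so Theorem \ref{main} applies.
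It gives a P-modification $Y_W$ and a factorization $W^\nu\to D_{Y_W}\to\Def(X)$.

Let $Z_W$ be the image of the first map.
Since $W^\nu\to W$ is birational, so is $Z_W\to W$.
If $Z_W$ were strictly contained in an irreducible closed subset, then by (1) the image of that subset would strictly contain $W$.
So $Z_W$ is a component.

{\bf Step 2:} We prove (3).

Since $Z_W$ maps onto $W$, the assignment is injective, and it sends smoothing components to smoothing components.
Conversely, let $Z$ be a smoothing component of some $D_Y$.
Choose an arc in $Z$ whose generic point lies neither on another component of $D_Y$ nor over the discriminant.
Its image $\gamma$ lies in a smoothing component $W$.
After a ramified reparametrization, $\gamma$ lifts to $W^\nu$, hence to $Z_W$.
By Lemma \ref{unique}, we have $Y=Y_W$, and our arc lies in $Z_W$.
Thus $Z=Z_W$.

{\bf Step 3:} We prove (4).

By Lemma \ref{countable}, there are finitely many $Y$, and they are klt.
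So $X$ and $Y$ have rational singularities, and $H^1(Y,\cO_Y)=0$.
Hence, for every deformation $Y_A$, the scheme $\Spec H^0(\cO_{Y_A})$ is a flat deformation of $X$, compatibly with base change \cite[\S~1]{Wah76}.
Completing $Y_A$ to an element of $D_Y(A)$ amounts to inducing this deformation from $\Def(X)$.
By versality of $\Def(X)$, the forgetful map from $D_Y$ to the functor of $\bQ$-Gorenstein deformations of $Y$ is smooth.
\end{proof}

\begin{corollary}\label{cor arcs}
Let $\cX_C\to C$ be a smoothing of $X$ over a smooth curve, whose classifying arc lies in a component $W$.
For every $m\geq 0$, the image of $\omega_{\cX_C/C}^{[m]}\to\omega_X^{[m]}$ is $\pi_*\omega_{Y_W}^{[m]}$.
In particular, it depends only on $W$.
\end{corollary}

\begin{proof}
Theorem \ref{main} gives a P-modification $Y$ that computes these images, and a lift of the arc to $D_Y$.
After a ramified reparametrization, the arc also lifts to $Z_W$.
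So $Y=Y_W$ by Lemma \ref{unique}.
\end{proof}

If $n\geq 3$ and $X$ is $\bQ$-Gorenstein, then $Y_W=X$ for every smoothing component $W$, by Lemma \ref{codim two} and Corollary \ref{cor arcs}; compare \cite{KK23}.
One might therefore expect $Y_W\to X$ to be small whenever $n\geq 3$.
This is not the case.

\begin{example}\label{example}
Fix $a\geq n\geq 3$.
Let $\cY$ be the total space of $\cO(-1)\oplus\cO(-a)$ on $\bP^{n-1}$, with homogeneous coordinates $y_1,\dots,y_n$ and fiber coordinates $x_1,x_2$.
Let $\cY\to\cX$ be the contraction of the zero section.
It is small, and $\omega_\cY=\cO(a+1-n)$ is relatively ample.
So $\cY$ is the Proj of the canonical algebra of $\cX$.
The function
\[
t=x_1y_1+x_2(y_2^a+\dots+y_n^a)
\]
has no critical points away from the zero section.
Thus $t\colon\cX\to\mathbb{A}^1$ is a smoothing of the isolated singularity $X=V(t)$.
The variety $X$ is a $\mathbb{G}_m$-quotient of the hypersurface $\{t=0\}\subset\mathbb{A}^{n+2}$, which has canonical singularities of type $cA$.
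So $X$ is of klt type by \cite{BGLM24}.
The associated P-modification $V(t)\subset\cY$ contains the zero section $\bP^{n-1}$ as a divisor over the singular point.
\end{example}

\begin{thebibliography}{BGLM24}

\bibitem[ABIP23]{ABIP23} K.~Ascher, D.~Bejleri, G.~Inchiostro, and Z.~Patakfalvi, \emph{Wall crossing for moduli of stable log pairs}, Ann. of Math. \textbf{198} (2023).

\bibitem[ACF20]{ACF20} K.~Altmann, A.~Constantinescu, and M.~Filip, \emph{Versality in toric geometry}, arXiv:2005.01884.

\bibitem[AH11]{AH11} D.~Abramovich and B.~Hassett, \emph{Stable varieties with a twist}, in Classification of algebraic varieties, Eur. Math. Soc., 2011.

\bibitem[Alt97]{Alt97} K.~Altmann, \emph{The versal deformation of an isolated toric Gorenstein singularity}, Invent. Math. \textbf{128} (1997).

\bibitem[BGLM24]{BGLM24} L.~Braun, D.~Greb, K.~Langlois, and J.~Moraga, \emph{Reductive quotients of klt singularities}, Invent. Math. \textbf{237} (2024).

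\bibitem[Bir12]{Bir12} C.~Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem[Chi13]{Chi13} A.~Chiecchio, \emph{Some properties and examples of log terminal$^+$ singularities}, arXiv:1301.4677.

\bibitem[Elk73]{Elk73} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{6} (1973).

\bibitem[FI21]{FI21} S.~Filipazzi and G.~Inchiostro, \emph{Moduli of $\bQ$-Gorenstein pairs and applications}, arXiv:2108.07988.

\bibitem[Fuj10]{Fuj10} O.~Fujino, \emph{Finite generation of the log canonical ring in dimension four}, Kyoto J. Math. \textbf{50} (2010).

\bibitem[Fuj17]{Fuj17} O.~Fujino, \emph{Foundations of the minimal model program}, MSJ Memoirs 35, 2017.

\bibitem[Hac14]{Hac14} C.~D.~Hacon, \emph{On the log canonical inversion of adjunction}, Proc. Edinb. Math. Soc. \textbf{57} (2014).

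\bibitem[HS01]{HS01} R.~H\"ubl and I.~Swanson, \emph{Discrete valuations centered on local domains}, J. Pure Appl. Algebra \textbf{161} (2001).

\bibitem[HX13]{HX13} C.~D.~Hacon and C.~Xu, \emph{Existence of log canonical closures}, Invent. Math. \textbf{192} (2013).

\bibitem[Kaw07]{Kaw07} M.~Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007).

\bibitem[KK23]{KK23} J.~Koll\'ar and S.~J.~Kov\'acs, \emph{KSB stability is automatic in codimension $\geq 3$}, arXiv:2304.09009.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kol91]{Kol91} J.~Koll\'ar, \emph{Flips, flops, minimal models, etc.}, Surveys in Differential Geometry \textbf{1} (1991).

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[Kol21]{Kol21} J.~Koll\'ar, \emph{Moishezon morphisms}, arXiv:2102.02614.

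\bibitem[Kol23]{Kol23} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.

\bibitem[KSB88]{KSB88} J.~Koll\'ar and N.~I.~Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. \textbf{91} (1988).

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 2026, github.com/openai/math.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\bQ$-pairs}, preprint, 2026, github.com/openai/math.

\bibitem[Pin74]{Pin74} H.~Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque \textbf{20} (1974).

\bibitem[PS26]{PS26} H.~Park and D.~Shin, \emph{Smoothing components of normal surface singularities and Koll\'ar's conjecture}, arXiv:2612.16025.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

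\bibitem[ST23]{ST23} K.~Sato and S.~Takagi, \emph{Deformations of log terminal and semi log canonical singularities}, Forum Math. Sigma \textbf{11} (2023).

\bibitem[Swa00]{Swa00} I.~Swanson, \emph{Linear equivalence of ideal topologies}, Math. Z. \textbf{234} (2000).

\bibitem[Wah76]{Wah76} J.~Wahl, \emph{Equisingular deformations of normal surface singularities, I}, Ann. of Math. \textbf{104} (1976).

\end{thebibliography}

\end{document}
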